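\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs,tabularx}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hh}{\mathbb H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\title{Cutoff and a random-phase Gaussian profile\\ for the overlapping cycles shuffle}
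\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The overlapping cycles shuffle on $n=m+k$ cards tosses a fair coin and moves either the $m$th or the $n$th card to the top. Angel, Peres and Wilson found that the relaxation time of one card depends on the Diophantine properties of $k/n$. Blumberg, Morris and Oberschelp bounded the mixing time of the whole deck up to a factor $\log^3n$, which left its order and the existence of cutoff undecided. Whenever $k/n$ stays away from $0$ and $1$, we prove total-variation cutoff at
\[
 \frac{\log n}{2\Gamma},\qquad
 \Gamma=\frac{\pi^2}{2n^3}\min_{(a,b)\in\Z^2\setminus\{0\}}
 \Bigl\{\frac{mn}{k}a^2+(am-2bk)^2\Bigr\},
\]
with a window of order $1/\Gamma$, and we determine the profile. For $k=\lfloor n/2\rfloor$ the cutoff time is $n^2\log n/(4\pi^2)$, twice the value suggested by the one-card gap, and the profile is a Bessel integral.

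We adapt two ideas from Jiang's analysis of the Rudvalis shuffle. The loss along a nonreversible sweep is compared, in a rotating frame, with a reversible Dirichlet form. A few Fourier statistics are then shown to use up a sharp bound on the divergence from uniformity. Here one coin displaces a positive fraction of the deck. We therefore condition on the number of heads, expose the cards one at a time, and measure divergence by relative entropy.
\end{abstract}

\tableofcontents

\section{Introduction and earlier work}

\subsection{The shuffle and the full-deck mixing problem}
Write $n=m+k$. A step of the overlapping cycles shuffle moves the card in position $n$ to the top if a fair coin shows heads, and the card in position $m$ if it shows tails. For $k=1$ this is the inverse of the Rudvalis shuffle. In that case the order $n^3\log n$ is due to Hildebrand~\cite{Hildebrand} and Wilson~\cite{Wilson}, and Jiang~\cite{Jiang} recently proved cutoff and found the profile.

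The general model was introduced by Jonasson~\cite{Jonasson}. Angel, Peres and Wilson~\cite{APW} computed the spectral gap $\gamma$ of the chain followed by a single card. When $k/n$ stays away from $0$ and $1$, their formula can be rewritten as
\begin{equation}\label{eq:APW}
 \gamma=(1+o(1))\frac{\pi^2}{2n^3}\min_{(a,b)\in\Z^2\setminus\{0\}}
 \Bigl\{\frac{n^2}{k}a^2+(am-2bk)^2\Bigr\}.
\end{equation}
For $k=\lfloor\alpha n\rfloor$, this has order $n^{-2}$ if $\alpha$ is rational and order $n^{-3/2}$ if $\alpha$ is badly approximable. They left open the mixing time of the entire deck, where the basic question is whether it lies within a factor $\log n$ of $1/\gamma$.

The best upper bounds known to us are those of Blumberg, Morris and Oberschelp~\cite{BMO}, which lose a factor $\log^3n$. They obtain $O(n^2\log^3n)$ for rational $\alpha$ and $O(n^{3/2}\log^3n)$ for the golden ratio. We show that the correct order is $\gamma^{-1}\log n$, and we find the leading constant, the window and the profile. Formula~\eqref{eq:APW} serves only for comparison and is not used in the proofs.

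\subsection{Main result}
Fix $\delta\in(0,1/2)$, and assume throughout that $k=k_n$ satisfies $\delta n\le k\le(1-\delta)n$. Let $\sigma_t\in\mathfrak S_n$ be the permutation produced by $t$ steps, and let $N_t$ be the number of heads among them. Then
\begin{equation}\label{eq:sign}
 \operatorname{sgn}\sigma_t=(-1)^{(m-1)t+kN_t}.
\end{equation}
If $k$ is odd, let $U_t$ be uniform on $\mathfrak S_n$. If $k$ is even, let $U_t$ be uniform on the permutations of sign $(-1)^{(m-1)t}$. The distance $d_n(t)=\norm{\Law(\sigma_t)-U_t}_{\TV}$ is nonincreasing, and $t_{\rm mix}(\varepsilon)$ is the first time it is at most $\varepsilon$.

For $\xi=(a,b)\in\Z^2$ define
\[
 \Gamma_\xi=\frac{\pi^2}{2n^3}\Bigl\{\frac{mn}{k}a^2+(am-2bk)^2\Bigr\},\qquad
 \Gamma=\min_{\xi\ne0}\Gamma_\xi,\qquad
 \vartheta_\xi(t)=\frac{2\pi}{n}(aN_t+bt).
\]
Let $\cM$ contain one member of each pair $\pm\xi\neq0$ with $\Gamma_\xi\le2\Gamma$. By Lemma~\ref{lem:modes}, $|\cM|\le9$. Define a random vector $\zeta(t)\in\mathbb C^{\cM}$ by
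\[
 \zeta_\xi(t)=\sqrt n\,e^{-\Gamma_\xi t-i\vartheta_\xi(t)}.
\]
Let $G\in\mathbb C^{\cM}$ be independent of $N_t$, with independent coordinates of density $\pi^{-1}e^{-|z|^2}$.

\begin{theorem}[Cutoff profile]\label{thm:main}
For fixed $s\in\mathbb R$ and $t=t_n(s)=\lfloor(\log n+2s)/(2\Gamma)\rfloor$,
\begin{equation}\label{eq:main}
 d_n(t)=\norm{\Law(G+\zeta(t))-\Law(G)}_{\TV}+o(1).
\end{equation}
\end{theorem}

The shift has deterministic length. Its direction is random and depends only on the number of heads.

\begin{corollary}[Mixing time and window]\label{cor:mix}
For every fixed $\varepsilon\in(0,1)$,
\[
 t_{\rm mix}(\varepsilon)=\frac{\log n}{2\Gamma}+O_\varepsilon\Bigl(\frac1\Gamma\Bigr).
\]
If $k=\lfloor\alpha n\rfloor$ and $\alpha\in(0,1)$ is badly approximable, this time has order $n^{3/2}\log n$.
\end{corollary}
\begin{proof}
The largest coordinate of $\zeta(t_n(s))$ has modulus $e^{-s}+o(1)$. So the first term on the right of~\eqref{eq:main} is $O(e^{-s})$. As $s\to-\infty$, testing whether that coordinate has modulus above $e^{-s}/2$ separates the two laws. Monotonicity of $d_n$ gives the expansion.

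If $\alpha$ is badly approximable, so is $2\alpha/(1-\alpha)=2k/m+O(1/n)$. Hence $|a-2kb/m|\ge cn^{-1/4}$ for all $(a,b)\ne0$ with $|b|\le n^{1/4}$. Now~\eqref{eq:form} and Lemma~\ref{lem:modes}(a) give $\Gamma\asymp n^{-3/2}$.
\end{proof}

\begin{corollary}[Rational ratios]\label{cor:rational}
Let $k=\lfloor pn/q\rfloor$, where $0<p<q$ are fixed and coprime. Put $\chi=1$ if $p$ and $q$ are both odd, and $\chi=2$ otherwise. For fixed $s\in\mathbb R$,
\[
 d_n\Bigl(\Bigl\lfloor\frac{n^2(\log n+2s)}{\pi^2\chi^2p(q-p)}\Bigr\rfloor\Bigr)
 \longrightarrow
 \int_0^\infty\bigl|\exp(-e^{-2s})\,I_0(2e^{-s}r)-1\bigr|\,re^{-r^2}\,dr,
\]
where $I_0(x)=\frac1{2\pi}\int_0^{2\pi}e^{x\cos u}\,du$.
\end{corollary}
\begin{proof}
A bound $\Gamma_\xi=O(n^{-2})$ forces $a,b$ to be bounded and, for large $n$, to satisfy $a(q-p)=2bp$. Thus $\cM$ consists of the single vector $(\chi p,\chi(q-p)/2)$, up to sign, and
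\[
 \Gamma=\frac{\pi^2\chi^2p(q-p)}{2n^2}\,(1+O(1/n)).
\]
For each fixed integer $j\ne0$ we have $|\E e^{ij\vartheta_\xi(t)}|=|\cos(\pi ja/n)|^t\to0$, so the phase becomes uniform. The density of $G+\eta$ relative to $G$ is $\exp(2\Re(\eta\bar z)-|\eta|^2)$. Averaging over $|\eta|=e^{-s}$ gives the stated limit at $t_n(s)$. The limit is continuous in $s$, so monotonicity allows the change of time by $o(1/\Gamma)$.
\end{proof}

\subsection{Why the rate $\Gamma$ appears}
Here is an informal account for rational ratios. Put $\kappa=k/n$. A card in the lowest $k$ positions advances only on heads. It therefore accumulates a random delay during a fraction $\kappa$ of the time, and the diffusion of this delay produces the gap $\gamma$.

All the cards in those positions read the same coins, however, and a delay common to the whole deck does not mix it. The useful noise received by a card is the coin multiplied by the \emph{centered} indicator of lying in the lowest $k$ positions. Its variance is $\kappa(1-\kappa)$ in place of $\kappa$. This explains the factor $m/n$ by which the first term of $\Gamma_\xi$ differs from that in~\eqref{eq:APW}. The common delay survives as the phase $\vartheta_\xi(t)$. The second term of $\Gamma_\xi$ comes from the choice that a card makes at position $m$, which it shares with no other card.

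\subsection{Plan of the proof}
The outline follows~\cite{Jiang}: we remove the rotation, compare a sweep with a reversible form, prove a divergence bound with the exact constant, and saturate it.

Two consecutive steps with one head and one tail can occur in either order, and the results differ by a three-cycle. A sweep of $O(n)$ steps thus contains many independent averagings. Section~\ref{sec:sweep} shows that together they dominate a Dirichlet form on a circulant graph with about $\sqrt n$ vertices. This comparison loses constants, so it is used only to remove fast modes. The exact rates of the slow modes come from a two-card computation in Section~\ref{sec:two}.

Section~\ref{sec:one} combines these inputs to find the law of one card given the positions of most other cards. In Section~\ref{sec:entropy} the chain rule turns this into a sharp entropy bound for all cards outside a small set. We choose that set to be compact in the circulant graph. The sweep comparison then shows that the entropy inside it disappears in time $o(1/\Gamma)$. Section~\ref{sec:profile} proves that the slow Fourier statistics account for all the entropy that remains.

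\section{Definitions, notation, and preliminary facts}

Constants denoted by $c,C$, or implicit in $O(\cdot)$ and $\asymp$, depend only on $\delta$ unless stated otherwise. We take $n$ large. The norm $\norm\cdot$ is the $\ell^2$ norm for counting measure.

\subsection{Entropy and Hellinger distance}
We write $\Hh$ for Shannon entropy, $I$ for mutual information, and $\KL$ for relative entropy. The squared Hellinger distance $\norm{\sqrt P-\sqrt{P'}}^2$ is convex, does not increase when both laws are pushed forward by a map, and is at most $\KL(P\|P')$. Suppose that $X$ has law $P$ or $P'$ according to a fair bit $\omega$. Then, with $\bar P=(P+P')/2$,
\begin{equation}\label{eq:JS}
 I(\omega;X)=\tfrac12\KL(P\|\bar P)+\tfrac12\KL(P'\|\bar P)
 \ge\tfrac14\norm{\sqrt P-\sqrt{P'}}^2.
\end{equation}
If $U$ is uniform on a set of at most $n$ points that supports $P$, then
\begin{equation}\label{eq:KLH}
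 \KL(P\|U)\le C\log n\,\norm{\sqrt P-\sqrt U}^2,
\end{equation}
because $z\log z-z+1\le C\log n\,(\sqrt z-1)^2$ on $[0,n]$.

\subsection{The two generators and the rotating frame}
Let $H=(1\,2\cdots n)$ and $T=(1\,2\cdots m)$. Step $s$ applies $H$ to the positions if its coin $\epsilon_s$ is $+1$, and $T$ if it is $-1$. Let $\sigma_{s,t}$ be the composition of steps $s+1,\ldots,t$, and let $\sigma_t=\sigma_{0,t}$. Cards are named by their initial positions, so card $x$ is at $\sigma_t(x)$ at time $t$. Positions $x\le m$ are \emph{upper} and the others are \emph{lower}. Put
\[
 \varrho(x)=\begin{cases}m+1-x,&x\le m,\\ 2(n+1-x),&x>m.\end{cases}
\]

A card in upper position $x$ at time $t$ occupies the \emph{slot} $t+\varrho(x)\bmod m$. In this frame the shuffle has a simple description. Step $s$ inspects slot $s\bmod m$. On tails nothing changes. On heads the card in that slot joins the back of a queue formed by the $k$ lower cards, and the card at the front takes its slot. A card that joins the queue leaves it at the $k$th subsequent head.

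The reflection $J(x)\equiv m+1-x\pmod n$ conjugates both $H$ and $T$ to their inverses. Hence
\begin{equation}\label{eq:reverse}
 \sigma_t^{-1}=J\widetilde\sigma_tJ,
\end{equation}
where $\widetilde\sigma_t$ is driven by the first $t$ coins in reverse order.

\subsection{Cells and Fourier modes}
Let $L=\lceil\sqrt n\rceil$, and let $g$ be an integer nearest to $2kL/m$. The \emph{cells} are
\[
 Q_j=\{x:\ \varrho(x)\bmod m\in[jm/L,(j+1)m/L)\},\qquad j\in\Z/L\Z.
\]
Each has size $\asymp\sqrt n$. We declare $Q_j$ adjacent to $Q_{j\pm1}$ and $Q_{j\pm g}$. For $\xi=(a,b)$ define
\[
 \phi_\xi(x)=\begin{cases}
 \exp(2\pi i b\varrho(x)/m),&x\le m,\\
 \exp(\pi i a\varrho(x)/k),&x>m,
 \end{cases}
 \qquad \widehat v(\xi)=\sum_xv(x)\phi_\xi(x).
\]
Note that $\phi_\xi\overline{\phi_\eta}=\phi_{\xi-\eta}$. Since $k\asymp m\asymp n$ and $|g/L-2k/m|\le1/L$,
\begin{equation}\label{eq:form}
 n\Gamma_\xi\asymp\frac{b^2}n+\Bigl(a-\frac{2kb}m\Bigr)^2
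 \asymp\frac{b^2}{L^2}+\Bigl(a-\frac{bg}L\Bigr)^2.
\end{equation}

\begin{lemma}[The lattice of modes]\label{lem:modes}
\leavevmode
\begin{itemize}
\item[(a)] $cn^{-2}\le\Gamma\le Cn^{-3/2}$.
\item[(b)] For $\lambda\ge1$, at most $9\lambda$ vectors satisfy $\Gamma_\xi\le\lambda\Gamma$. Consequently
\begin{equation}\label{eq:modesum}
 \sum_{\xi\ne0}(\Gamma_\xi/\Gamma)e^{-\Gamma_\xi t}\le Ce^{-\Gamma t}\qquad(t\ge1/(2\Gamma)).
\end{equation}
\item[(c)] If $0<\Gamma_\xi\le n^{-7/5}$, then $|a|+|b|\le Cn^{3/10}$ and $\sum_x\phi_\xi(x)=0$.
\item[(d)] If $x\in Q_j$, then $|\phi_\xi(x)-e^{2\pi ibj/L}|\le C\sqrt{n\Gamma_\xi}$.
\end{itemize}
\end{lemma}
\begin{proof}
The points $(b/\sqrt n,a-2kb/m)$ form a lattice of covolume $n^{-1/2}$ whose nonzero vectors have length at least $n^{-1/2}$. Minkowski's theorem and~\eqref{eq:form} give~(a). In the Euclidean norm $\sqrt{\Gamma_\xi}$, the open discs of radius $\sqrt\Gamma/2$ about integer points are disjoint. Comparing areas gives~(b).

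In~(c), equation~\eqref{eq:form} gives $|b|\le Cn^{3/10}$ and $|a-2kb/m|\le Cn^{-1/5}$. Thus $0<|a|<k$ and $0<|b|<m$, and $\phi_\xi$ sums to zero on each of the two parts of the deck. Finally, the difference in~(d) is at most $C|b|/L+C|a-2kb/m|$.
\end{proof}

Set $\Lambda=n^{1/50}$, and call $\cL=\{\xi\ne0:\Gamma_\xi\le\Lambda\Gamma\}$ the set of \emph{slow} modes. For $n^{-1/900}\le\theta\le1$, a set $A\subseteq[n]$ is \emph{$\theta$-spread} if $|A\cap Q_j|\ge\theta\sqrt n$ for every $j$. It is \emph{balanced} if $|\widehat{\ind_A}(\xi)|\le n^{3/5}$ whenever $0<\Gamma_\xi\le4\Lambda\Gamma$. If $A$ has both properties, then $|A|\ge\theta n$, and expanding the square gives
\begin{equation}\label{eq:gram}
 \Biggl|\frac1{|A|}\sum_{x\in A}\Bigl|\sum_{\xi\in\cL\cup\{0\}}c_\xi\phi_\xi(x)\Bigr|^2-\sum_\xi|c_\xi|^2\Biggr|
 \le n^{-1/5}\sum_\xi|c_\xi|^2.
\end{equation}

\subsection{A list of symbols}
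\begin{center}
\begin{tabularx}{0.95\textwidth}{@{}lX@{}}
\toprule
Symbol & Meaning\\
\midrule
$\tau=28n$ & number of steps in a sweep\\
$Q_j$, $\cD_A$ & cells, and the reversible form on a set $A$ of positions\\
$\cM\subseteq\cL$ & leading modes (up to sign) and slow modes\\
$Y_t(x)$ & change in the phase of card $x$, with the common delay removed\\
$u_t$, $v_t$ & conditional law of a hidden card, and its centered version\\
$D_t$, $D_t[A]$ & entropy deficit, given $N_t$, of the deck and of the cards outside $A$\\
$\Delta_t$ & entropy gained by $(\sigma_t,N_t)$ in one step\\
\bottomrule
\end{tabularx}
\end{center}

\section{Comparison of a sweep with a reversible form}\label{sec:sweep}

For $A\subseteq[n]$ and a function $F$ from $A$ to a Hilbert space, define
\[
 \cD_A(F)=\sum_E\frac{|E|(|E|-2)_+}{n}\sum_{x\in E}\norm{F(x)-\bar F_E}^2.
\]
Here $E$ runs over the $2L$ sets $A\cap(Q_j\cup Q_{j+1})$ and $A\cap(Q_j\cup Q_{j+g})$, and $\bar F_E$ is the average of $F$ on $E$. Call a triple of positions \emph{linked} if it lies in the union of two adjacent cells. A triple lies in at most four of the sets $E$, so
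\begin{equation}\label{eq:triples}
 \cD_A(F)\le\frac4n\sum_{\text{linked }\{x,y,z\}\subseteq A}
 \bigl(\norm{F(x)-F(y)}^2+\norm{F(y)-F(z)}^2+\norm{F(z)-F(x)}^2\bigr).
\end{equation}
We will also use the following decomposition for a disjoint union $E=E_1\cup E_2$:
\begin{equation}\label{eq:anova}
 \sum_{E}\norm{F-\bar F_E}^2=\sum_{i=1}^2\sum_{E_i}\norm{F-\bar F_{E_i}}^2
 +\frac{|E_1||E_2|}{|E|}\norm{\bar F_{E_1}-\bar F_{E_2}}^2.
\end{equation}

\subsection{Gates and three-card meetings}
Group the steps into pairs $(1,2),(3,4),\ldots$. A pair with one head and one tail is a \emph{gate}, and the order of its two coins is its \emph{orientation}. Given the number of heads in every pair, the orientations are independent fair bits.

The products $HT$ and $TH$ agree outside $\{m-1,m,n\}$. They send $(m-1,m,n)$ to $(m+1,2,1)$ and $(1,m+1,2)$, respectively. We say that the cards at $m-1,m,n$ just before a gate \emph{meet} at that gate. Reversing its orientation permutes the later trajectories of these three cards cyclically. At even times no other card is affected.

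\begin{lemma}[Meeting probability]\label{lem:meet}
Three cards that start at a linked triple meet at a gate during the first $\tau=28n$ steps with probability at least $c/n$.
\end{lemma}
\begin{proof}
Call the three cards marked. We use at most seven stages of $4n$ steps each.

\emph{Parking.} During the first stage, replace the coin by tails whenever the inspected slot holds a marked card. This affects $O(1)$ coins. By Kolmogorov's inequality, with probability at least $1/2$ the modified number of heads by time $s$ is $s/2+O(\sqrt n)$ for all $s\le4n$. Each marked card $x$ then ends the stage in the upper part, in a slot $\varrho(x)+O(\sqrt n)$. The modified sequence has density at most $2^{O(1)}$ relative to fair coins. So this outcome has probability at least $c$ for the true shuffle.

\emph{Advancing.} Suppose that all marked cards are upper at the start of a stage. Select one, and let $s$ be the first step of the stage that inspects its slot. Choose a step $s'=s+2k+O(\sqrt n)$ that inspects neither of the other two marked slots. Require heads at $s$ and $s'$, and exactly $k-1$ heads strictly between them. Within the stage, also require tails at all inspections of the other two slots, and at all inspections of slot $s'$ after step $s'$.

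Only $O(1)$ coins are prescribed individually, so by Stirling's formula this event has probability at least $c/\sqrt n$. It moves the selected card to slot $s'$ and leaves the other two in place. Summing over $s'$, we can advance the selected slot by some amount $2k+O(\sqrt n)$ with probability at least $c$, even if boundedly many destinations are forbidden.

\emph{Meeting.} Since the triple is linked, there is a $z$ such that after parking each marked slot is $z+O(\sqrt n)$ or $z-2k+O(\sqrt n)$ modulo $m$. At most three advances bring all three to $z+O(\sqrt n)$. Advance the first card once more, to a slot $j=z+2k+O(\sqrt n)$ that is not next to the slot of the third card. So far the probability is at least $c$.

Two stages remain. Let $s$ be the first step of the last stage that inspects the slot of the third card. Choose $s'\equiv j\pmod m$ with $s'=s+2k+O(\sqrt n)$, and let $s''=s'\pm1$ be the step paired with $s'$. In the next-to-last stage, advance the second card to slot $s''$ exactly. This has probability at least $c/\sqrt n$.

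In the last stage, require heads at $s$ and $s'$ with exactly $k-1$ heads between them. Require tails at $s''$ and at all inspections of the first two marked slots before step $s'$. This again has probability at least $c/\sqrt n$. The pair $\{s',s''\}$ is then a gate. Just before it, the first two cards occupy $\{m-1,m\}$ and the third is at $n$.
\end{proof}

\begin{lemma}[The averagings contained in one sweep]\label{lem:sweep}
For every $A\subseteq[n]$ there is a $\sigma$-field $\cG$, determined by the first $\tau$ coins and an independent auxiliary variable, with the following properties.
\begin{itemize}
\item[(a)] For even $s\le\tau$, both $N_s$ and $\sigma_s|_{A^c}$ are $\cG$-measurable.
\item[(b)] $\sigma_\tau=\sigma^\circ\prod_i\mathsf c_i^{\omega_i}$, where the $\mathsf c_i$ are disjoint three-cycles supported in $A$. The permutations $\sigma^\circ$ and $\mathsf c_i$ are $\cG$-measurable, and given $\cG$ the $\omega_i\in\{0,1\}$ are independent and fair.
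\item[(c)] Every deterministic $F$ satisfies $\E\sum_i\sum_{x\in A}\norm{F(x)-F(\mathsf c_ix)}^2\ge c\,\cD_A(F)$.
\end{itemize}
\end{lemma}
\begin{proof}
Cut the sweep at even times into $O(1)$ intervals of length at most $\delta n/2$, and pick one uniformly. After a gate, its three cards occupy $\{1,2,m+1\}$. They need at least $\min(m-3,k-1)$ steps to return to $\{m-1,m,n\}$. So the gates in the chosen interval involve disjoint triples of cards. For the same reason, the cards entering each of these gates do not depend on the orientations in the interval.

Let $\cG$ reveal the interval and all the coins, except for the orientations of those gates in the interval whose three cards belong to $A$. Then (a) and (b) hold. By Lemma~\ref{lem:meet}, each linked triple in $A$ is the support of some $\mathsf c_i$ with probability at least $c/n$. Now~\eqref{eq:triples} gives~(c).
\end{proof}

\subsection{The form controls all but the slow modes}
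\begin{lemma}[Slow-mode reduction]\label{lem:spectral}
Let $A$ be $\theta$-spread, and let $v$ be a real function supported on $A$ with sum zero. Then
\begin{equation}\label{eq:spectral}
 \norm v^2\le\beta\sum_{\xi\in\cL}|\widehat v(\xi)|^2+\frac{C}{\theta^3n\Lambda\Gamma}\cD_A(v)
\end{equation}
with $\beta=8/(\theta n)$. If $A$ is also balanced, one may take $\beta=(1+2n^{-1/5})/|A|$.
\end{lemma}
\begin{proof}
Let $\bar v_j$ be the average of $v$ on $A\cap Q_j$, and expand
$\bar v_j=\sum_{-L/2<b\le L/2}c_be^{2\pi ibj/L}$. Then
\begin{equation}\label{eq:coeff}
 \sum_b|c_b|^2=\frac1L\sum_j\bar v_j^2\le\frac{\norm v^2}{\theta n}.
\end{equation}
Put $\xi(b)=(a,b)$, where $a$ is an integer nearest to $bg/L$. By~\eqref{eq:anova}, Parseval's identity and~\eqref{eq:form},
\begin{align*}
 \cD_A(v)&\ge c\theta^2\sum_j\sum_{A\cap Q_j}(v-\bar v_j)^2
 +c\theta^3\sqrt n\sum_j\bigl[(\bar v_j-\bar v_{j+1})^2+(\bar v_j-\bar v_{j+g})^2\bigr]\\
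 &\ge c\theta^2\sum_j\sum_{A\cap Q_j}(v-\bar v_j)^2+c\theta^3n^2\sum_b\Gamma_{\xi(b)}|c_b|^2.
\end{align*}

Let $\psi=\sum c_b\phi_{\xi(b)}$, summed over $\xi(b)\in\cL\cup\{0\}$. We pass from $v$ to $\ind_A\psi$ in three moves: average in each cell, discard the other frequencies, and replace cell characters by the functions $\phi_\xi$. The last display controls the first two moves, since $n\Lambda\Gamma\le1$. By Lemma~\ref{lem:modes}(b),(d) and~\eqref{eq:coeff}, the squared error of the third is at most $C\Lambda^2n\Gamma\theta^{-1}\norm v^2$. Thus
\[
 \norm{v-\ind_A\psi}^2\le\frac{C}{\theta^3n\Lambda\Gamma}\cD_A(v)+n^{-2/5}\norm v^2.
\]
Write $S=\sum_{\cL}|\widehat v(\xi)|^2$, and let $r$ be the $\ell^2$ norm of the coefficients of $\psi$. Since $\widehat v(0)=0$,
\[
 \norm v^2-\norm{v-\ind_A\psi}^2\le2r\sqrt S-\norm{\ind_A\psi}^2.
\]
By~\eqref{eq:coeff}, the right side is at most $\norm v^2/4+4S/(\theta n)$. If $A$ is balanced, \eqref{eq:gram} bounds it by $S/((1-n^{-1/5})|A|)$. Rearranging proves both claims.
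\end{proof}

\section{Two cards and their common noise}\label{sec:two}

Put $\kappa=k/n$ and $f(x)=\kappa-\ind_{\{x>m\}}$. We first show that two cards visit the queue at nearly uncorrelated times, long before their positions have mixed.

\begin{lemma}[Overlap in the queue]\label{lem:overlap}
Let $\tau_0=\lceil n^{6/5}\rceil$. Uniformly over $x\ne y$,
\[
 \Bigl|\E\sum_{s<\tau_0}f(\sigma_sx)f(\sigma_sy)\Bigr|\le C\tau_0n^{-1/10}.
\]
\end{lemma}
\begin{proof}
Let $\omega_1,\omega_2,\ldots$ be the indicators of heads at the successive steps that card $x$ begins at position $m$. Define $\omega'_1,\omega'_2,\ldots$ likewise for $y$. Each of these coins is selected before it is tossed, and no coin is selected for both cards. Hence all these bits are independent and fair.

Define an idealized trajectory of $x$ that uses the same bits, but in which each stay in the queue lasts exactly its mean. This mean is $2k$, or $\varrho(x)$ for an initial stay. The true length of a stay differs from its mean by $O(\sqrt n)$ in expectation. Only the first $O(\tau_0/n)$ stays can begin before time $\tau_0$. So the true and idealized values of $f$ disagree at an expected number $O((\tau_0/n)^2\sqrt n)=O(\tau_0n^{-3/10})$ of times. It suffices to treat the two idealized trajectories, which are independent.

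Let $S_i=\omega_1+\cdots+\omega_i$. The idealized card reads $\omega_{i+1}$ at step $t_0+im+2kS_i$, where $t_0\le2n$ is deterministic. For $s\ge t_0$, it is therefore in the queue at time $s$ with probability
\begin{equation}\label{eq:renewal}
 \frac12\sum_{i\ge0}\Pp(S_i=j_i),\qquad j_i=\Bigl\lfloor\frac{s-t_0-im}{2k}\Bigr\rfloor.
\end{equation}
Let $\lambda=(s-t_0)/n$ be large. We have $j_i-i/2=\frac n{2k}(\lambda-i)+O(1)$. By Hoeffding's inequality, the terms with $|i-\lambda|>\lambda^{11/20}$ sum to $O(1/\lambda)$. For the remaining terms, the binomial local limit theorem gives
\[
 \Pp(S_i=j_i)=\sqrt{\frac2{\pi i}}\,e^{-2(j_i-i/2)^2/i}+O(i^{-3/2})
 =\sqrt{\frac2{\pi\lambda}}\exp\Bigl(-\frac{n^2(\lambda-i)^2}{2k^2\lambda}\Bigr)+O(\lambda^{-19/20}).
\]
Comparing the sum with an integral shows that~\eqref{eq:renewal} equals $\kappa+O(\lambda^{-2/5})$. Thus each idealized mean of $f$ at time $s$ is $O((1+s/n)^{-2/5})$. Multiplying the two means and summing over $s<\tau_0$ gives $O(\tau_0n^{-4/25})$.
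\end{proof}

Fix $\xi=(a,b)$. A step multiplies the value of $\phi_\xi$ at an upper card by $e^{-2\pi ib/m}$, whichever side the coin shows. At a lower card the factor is $e^{-2\pi ia/k}$ on heads and $1$ on tails. These rules also hold at positions $m$ and $n$. They give the exact identity
\begin{equation}\label{eq:phase}
 e^{i\vartheta_\xi(t)}\phi_\xi(\sigma_tx)=\phi_\xi(x)e^{iY_t(x)},\qquad
 Y_t(x)=\sum_{s=1}^tf(\sigma_{s-1}x)(\mu+\nu\epsilon_s),
\end{equation}
where $\nu=\pi a/k$ and $\mu=\pi(am-2bk)/(km)$. In these variables,
\begin{equation}\label{eq:rate}
 2\Gamma_\xi=\kappa(1-\kappa)\nu^2+\frac{k^2m^2}{n^3}\mu^2.
\end{equation}

\begin{proposition}[Decay of a slow mode]\label{prop:two}
Suppose that $0<\Gamma_\xi\le n^{-7/5}$. For every $t\ge0$ we have $\E Y_t(x)^2\le C\Gamma_\xi(t+n)$. Moreover, every $v\in\mathbb C^n$ satisfies
\begin{equation}\label{eq:two}
 \E\Bigl|\sum_xv(x)\bigl(e^{iY_t(x)}-e^{-\Gamma_\xi t}\bigr)\Bigr|^2\le Cn^{9/10}\norm v^2.
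\end{equation}
\end{proposition}
\begin{proof}
Set $h(x)=-\kappa(x-1)$ for $x\le m$ and $h(x)=-(1-\kappa)\varrho(x)$ for $x>m$. A direct check gives $h(x)-\frac12[h(Hx)+h(Tx)]=f(x)$. Therefore
\[
 Y_t(x)=M_t(x)+\mu\,[h(x)-h(\sigma_tx)],\qquad M_t(x)=\sum_{s=1}^t\epsilon_s\,q(\sigma_{s-1}x),
\]
where
\[
 q(x)=\nu f(x)+\mu(1-\kappa)\ind_{\{x>m\}}-\mu\frac{km}n\ind_{\{x=m\}}.
\]
By~\eqref{eq:rate}, $|\nu|\le C\sqrt{\Gamma_\xi}$ and $|\mu|\le C\sqrt{\Gamma_\xi/n}$. Hence $|Y_t-M_t|\le C\sqrt{n\Gamma_\xi}$. Visits to position $m$ are at least $m$ steps apart, so the martingale $M_t(x)$ has quadratic variation at most $C\Gamma_\xi(t+n)$ on every trajectory. This proves the first claim. It also makes $M_{\tau_0}(x)$ sub-Gaussian, so that $\E|M_{\tau_0}(x)|^3\le C(\Gamma_\xi\tau_0)^{3/2}$.

We next compute second moments. The equation for $h$ gives $\E\sum_{s<\tau_0}f(\sigma_sx)=O(n)$. Applying the same difference operator to $\varrho(x)\ind_{\{x>m\}}$ yields $\ind_{\{x>m\}}-k\ind_{\{x=m\}}$. So the expected number of visits to $m$ is $\tau_0/n+O(1)$. Since $f^2=\kappa(1-\kappa)+(2\kappa-1)f$, equation~\eqref{eq:rate} gives
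\[
 \E M_{\tau_0}(x)^2=2\Gamma_\xi\tau_0\,(1+O(n^{-1/5})).
\]
Two distinct cards are never at $m$ together. For $x\ne y$, Lemma~\ref{lem:overlap} therefore gives
\[
 \E M_{\tau_0}(x)M_{\tau_0}(y)=\nu^2\,\E\sum_{s<\tau_0}f(\sigma_sx)f(\sigma_sy)+O(\Gamma_\xi\tau_0n^{-1/2})
 =O(\Gamma_\xi\tau_0n^{-1/10}).
\]

As $\Gamma_\xi\tau_0\le2n^{-1/5}$, Taylor's formula now shows that, uniformly in $x\ne y$,
\[
 \E e^{iM_{\tau_0}(x)}=e^{-\Gamma_\xi\tau_0}+O(\Gamma_\xi\tau_0n^{-1/10}),\qquad
 \E e^{i(M_{\tau_0}(x)-M_{\tau_0}(y))}=e^{-2\Gamma_\xi\tau_0}+O(\Gamma_\xi\tau_0n^{-1/10}).
\]
Apply these estimates conditionally on successive blocks of $\tau_0$ steps. The errors are summed against a geometric series with ratio at most $e^{-\Gamma_\xi\tau_0}$, so they total $O(n^{-1/10})$. An incomplete last block costs $O(\sqrt{\Gamma_\xi\tau_0})$, and so does replacing $M$ by $Y$. Thus, for all $t$,
\[
 \E e^{iY_t(x)}=e^{-\Gamma_\xi t}+O(n^{-1/10}),\qquad
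 \E e^{i(Y_t(x)-Y_t(y))}=e^{-2\Gamma_\xi t}+O(n^{-1/10}).
\]
Expanding the left side of~\eqref{eq:two} bounds it by $4\norm v^2+Cn^{-1/10}\norm v_1^2$. Cauchy--Schwarz completes the proof.
\end{proof}

\section{The law of one card given most of the deck}\label{sec:one}

All times in this section are even. Let $A$ be a set of \emph{hidden} cards, and let $u_0$ be a probability vector supported on $A$. The pair $(A,u_0)$ may be random, provided that it is independent of the coins and $|A|$ is deterministic. Let $\cF_t$ be generated by this pair and by $N_s$ and $\sigma_s|_{A^c}$ for even $s\le t$. Define
\[
 A_t=\sigma_t(A),\qquad u_t=\E[u_0\circ\sigma_t^{-1}\mid\cF_t],\qquad v_t=u_t-\frac{\ind_{A_t}}{|A|}.
\]
If $u_0$ is the point mass at $x$, then $u_t$ is the conditional law of the position of card $x$. We always have $\norm{v_t}\le1$ and $\norm{v_t}_1\le2$.

The observations made after time $s$ are functions of $\cF_s$ and the later coins. So, given $\cF_t$, the permutations $\sigma_s$ and $\sigma_{s,t}$ are independent, and $\sigma_s$ has the same law as it has given $\cF_s$. Consequently
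\begin{equation}\label{eq:markov}
 v_t=\E[v_s\circ\sigma_{s,t}^{-1}\mid\cF_t]\qquad(s\le t).
\end{equation}
In particular, the process restarts from $(A_s,u_s)$ at time $s$, and $\norm{v_t}$ is nonincreasing.

\begin{lemma}[Norm lost in a sweep]\label{lem:loss}
$\E\norm{v_t}^2-\E\norm{v_{t+\tau}}^2\ge c\,\E\cD_{A_t}(v_t)$.
\end{lemma}
\begin{proof}
By restarting, we may take $t=0$ and deterministic initial data. The field $\cG$ of Lemma~\ref{lem:sweep} contains $\cF_\tau$. Jensen's inequality and the disjointness of the three-cycles give
\[
 \E\norm{v_\tau}^2\le\E\norm{\E[v_0\circ\sigma_\tau^{-1}\mid\cG]}^2
 =\norm{v_0}^2-\frac14\E\sum_i\norm{v_0-v_0\circ\mathsf c_i}^2.
\]
Apply Lemma~\ref{lem:sweep}(c).
\end{proof}

\subsection{Hidden sets that are always spread}
\begin{proposition}[Conditional one-card asymptotics]\label{prop:one}
Let $2/\Gamma\le t\le(\log n)/\Gamma$.
\begin{itemize}
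\item[(a)] Suppose that each $A_s$ is $\theta$-spread with probability at least $1-n^{-10}$. Then
\[
 \E\norm{v_t}^2\le\frac{C}{\theta n}e^{-2\Gamma t}.
\]
\item[(b)] Suppose that each $A_s$ is $\theta$-spread and balanced with probability at least $1-n^{-10}$. Then the real function
$w_t=\sum_{\xi\in\cL}e^{-\Gamma_\xi t-i\vartheta_\xi(t)}\widehat v_0(\xi)\overline{\phi_\xi}$ satisfies $|w_t|\le Ce^{-\Gamma t}$ and
\[
 \E\frac1{|A|}\sum_{y\in A_t}\bigl(|A|v_t(y)-w_t(y)\bigr)^2\le Cn^{-1/200}e^{-2\Gamma t}.
\]
\end{itemize}
\end{proposition}
\begin{proof}
Put $V(t)=\E\norm{v_t}^2$ and $z_t(\xi)=e^{i\vartheta_\xi(t)}\widehat v_t(\xi)$. For a random vector $z$ indexed by $\cL$, let $\norm z_*^2=\E\sum_\xi|z(\xi)|^2$. Let $\mathsf R_t$ multiply coordinate $\xi$ by $e^{-\Gamma_\xi t}$. Since $|z_t(\xi)|\le2$, we always have $\norm{z_t}_*\le6\sqrt\Lambda$. Let $\beta$ be the coefficient in Lemma~\ref{lem:spectral} for the case at hand. In both cases $1/n\le\beta\le8/(\theta n)$.

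\emph{The norm follows the slow coefficients.} Lemmas~\ref{lem:spectral} and~\ref{lem:loss} give
\[
 V(t)\le\beta\norm{z_t}_*^2+K\,[V(t)-V(t+\tau)]+n^{-10},
\]
where $K=C/(\theta^3n\Lambda\Gamma)$ satisfies $1\le K\le Cn^{-1-1/60}/\Gamma$. Equivalently,
\[
 V(t+\tau)\le(1-K^{-1})V(t)+K^{-1}\bigl(\beta\norm{z_t}_*^2+n^{-10}\bigr).
\]
Choose a multiple $\tau_1$ of $\tau$ with $\tau_1\asymp n^{-1/100}/\Gamma$. Then $\tau_1/(K\tau)\ge cn^{1/150}$, and iteration yields
\begin{equation}\label{eq:follow}
 V(t)\le\beta\max_{t-\tau_1\le s\le t}\norm{z_s}_*^2+2n^{-10}\qquad(t\ge\tau_1).
\end{equation}

\emph{The slow coefficients evolve almost deterministically.} The phase $\vartheta_\xi(t)$ is $\cF_t$-measurable. So~\eqref{eq:markov}, \eqref{eq:phase}, Proposition~\ref{prop:two} and Jensen's inequality give
\begin{equation}\label{eq:evolve}
 \norm{z_t-\mathsf R_{t-s}z_s}_*^2\le C\Lambda n^{9/10}V(s)\qquad(s\le t).
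\end{equation}
Let $\Xi$ be the larger of $1$ and $\max_{t\le(\log n)/\Gamma}e^{\Gamma t}\norm{z_t}_*$. For $\tau_1\le t\le(\log n)/\Gamma$, inequality~\eqref{eq:follow} gives $V(t)\le C\beta\Xi^2e^{-2\Gamma t}$. Split $[\tau_1,t]$ into at most $2\log n$ intervals of length at most $1/\Gamma$, apply~\eqref{eq:evolve} on each, and telescope. Since $\mathsf R_s$ has norm $e^{-\Gamma s}$,
\[
 \norm{z_t-\mathsf R_{t-\tau_1}z_{\tau_1}}_*
 \le C\log n\,(\Lambda n^{9/10}\beta)^{1/2}\,\Xi e^{-\Gamma t}\le n^{-1/30}\Xi e^{-\Gamma t}.
\]
It follows that $\Xi\le C\sqrt\Lambda+n^{-1/30}\Xi$. Thus $\Xi\le Cn^{1/100}$, and the last display is at most $n^{-1/50}e^{-\Gamma t}$.

For the first $\tau_1$ steps we use $\norm{v_0}_1\le2$ and the bound on $\E Y_t(x)^2$. They give
\[
 \E|z_{\tau_1}(\xi)-e^{-\Gamma_\xi\tau_1}z_0(\xi)|^2\le C\Gamma_\xi\tau_1.
\]
Multiply by $e^{-2\Gamma_\xi(t-\tau_1)}$ and sum using~\eqref{eq:modesum}. Together with the previous estimate, this proves
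\begin{equation}\label{eq:predict}
 \norm{z_t-\mathsf R_tz_0}_*\le Cn^{-1/200}e^{-\Gamma t}\qquad(1\le\Gamma t\le\log n).
\end{equation}
Also $\norm{\mathsf R_tz_0}_*\le Ce^{-\Gamma t}$ and $|w_t|\le Ce^{-\Gamma t}$ by~\eqref{eq:modesum}. Substitution in~\eqref{eq:follow} proves~(a).

\emph{The prediction uses the whole norm.} Put $S=\norm{\mathsf R_tz_0}_*^2$ and $\eta=n^{-1/200}e^{-2\Gamma t}$. By~\eqref{eq:modesum}, changing $t$ by at most $\tau_1$ changes $S$ by $O(\eta)$. In case~(b), we therefore obtain from~\eqref{eq:follow}, \eqref{eq:predict} and~\eqref{eq:gram} that
\[
 |A|V(t)\le S+O(\eta),\qquad
 \E\sum_yv_t(y)w_t(y)=S+O(\eta),\qquad
 \E\frac1{|A|}\sum_{y\in A_t}w_t(y)^2=S+O(\eta).
\]
Expanding the square proves~(b).
\end{proof}

\subsection{Every large hidden set becomes spread}
\begin{lemma}[Spreading]\label{lem:spread}
There is an even time $t_1=O(\sqrt{\log n}/\Gamma)$ with the following property. If $|B|\ge n/\log^9n$ and $t\ge t_1$, then $\sigma_t(B)$ is $(\log n)^{-10}$-spread with probability at least $1-n^{-10}$.
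\end{lemma}
\begin{proof}
Take $A=[n]$, which is balanced and $c$-spread. For deterministic $u_0$, the field $\cF_t$ records just the number of heads in each pair. Let $t'=2\lceil\sqrt{\log n}/\Gamma\rceil$. By Proposition~\ref{prop:one}(b) and Markov's inequality, for every $u_0$,
\[
 \sqrt n\norm{v_{t'}}\le Ce^{-\Gamma t'}+n^{-1/800}\le\tfrac12(\log n)^{-9}
\]
except with probability $Cn^{-1/400}$. Put $t_1=6000t'$. The process restarts at each multiple of $t'$ and its norm never increases. So for $t\ge t_1$ we have $\norm{v_t}_1\le\frac12(\log n)^{-9}$ except with probability $Cn^{-15}$.

Fix a cell $Q$. Apply this estimate to the reversed coins, with $u_0$ uniform on $JQ$. By~\eqref{eq:reverse}, $|\sigma_t(B)\cap Q|=|JB\cap\widetilde\sigma_t(JQ)|$. Hence, except with probability $Cn^{-15}$,
\[
 \E\bigl[\,|\sigma_t(B)\cap Q|\mid\cF_t\bigr]\ge\tfrac12|Q|(\log n)^{-9}.
\]

Now condition on $\cF_t$, and put $\psi_s(x)=\Pp(\sigma_{s,t}x\in Q\mid\cF_t)$. As the orientations are revealed, $\sum_{x\in B}\psi_s(\sigma_sx)$ is a martingale that changes only at gates. At a gate, $\psi_s$ is the average of $\psi_{s+2}\circ HT$ and $\psi_{s+2}\circ TH$. Half the difference of these two functions is supported on three positions and has squared norm $\norm{\psi_{s+2}}^2-\norm{\psi_s}^2$. The squared martingale increment is at most three times this number.

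These bounds are $\cF_t$-measurable and sum to at most $3|Q|$. By Azuma's inequality, $|\sigma_t(B)\cap Q|$ falls more than $\frac14|Q|(\log n)^{-9}$ below its conditional mean with probability at most $\exp(-c\sqrt n/\log^{18}n)$. A union bound over the cells finishes the proof.
\end{proof}

\section{A sharp-window entropy bound for the full deck}\label{sec:entropy}

Call $t$ \emph{critical} if it is even and $|\Gamma t-\frac12\log n|\le C_0$. Here $C_0$ is an arbitrary fixed number, on which constants may now depend. For $|A|\ge2$ define
\[
 D_t[A]=\log\frac{n!}{|A|!}-\Hh\bigl(\sigma_t|_{A^c}\bigm|N_t\bigr),\qquad
 D_t=\log\frac{n!}2-\Hh(\sigma_t\mid N_t).
\]
By~\eqref{eq:sign}, $D_t[A]=D_t$ when $|A|=2$. For $x\in A$ and $|A|\ge3$, the chain rule gives
\begin{equation}\label{eq:chain}
 \iota_t(x,A):=D_t[A\setminus\{x\}]-D_t[A]=\E\,\KL\bigl(P\,\|\,\mathrm{Unif}(\sigma_tA)\bigr)\ge0,
\end{equation}
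where $P$ is the law of $\sigma_t(x)$ given $N_t$ and $\sigma_t|_{A^c}$.

\subsection{The cards outside a large set}
Write $\zeta=\zeta(t)$ and define
\[
 W(x,y)=\frac2{\sqrt n}\Re\sum_{\xi\in\cM}\zeta_\xi\,\phi_\xi(x)\overline{\phi_\xi(y)}.
\]
At critical times $\norm\zeta\le C$ and $|W|\le Cn^{-1/2}$.

\begin{lemma}[One term of the chain rule]\label{lem:term}
Let $t$ be critical. Let $A$ be a uniform set of a given size at least $n^{0.999}$, and let $x$ be uniform in $A$, both independent of the coins. Then
\[
 \E\,\iota_t(x,A)\le\frac{\norm\zeta^2}n+O(n^{-1-1/400}).
\]
Moreover, $\E\sum_{x\in[n]}W(x,\sigma_tx)=2\norm\zeta^2+o(1)$.
\end{lemma}
\begin{proof}
Each $A_s$ is a uniform set. By Hoeffding's inequality for sampling without replacement~\cite{Hoeffding63}, it is balanced and $n^{-1/900}$-spread except with superpolynomially small probability. Apply Proposition~\ref{prop:one}(b) with $u_0$ the point mass at $x$.

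When $A$ is balanced, $\widehat v_0(\xi)=\phi_\xi(x)+O(n^{-1/5})$. By~\eqref{eq:modesum}, the modes with $\Gamma_\xi>2\Gamma$ contribute $O(n^{-3/4})$ to $w_t$. So in this case $w_t=W(x,\cdot)+O(n^{-7/10})$. Write
\[
 |A|P(y)=1+W(x,y)+r(y)\qquad(y\in A_t).
\]
The law $P$ is the conditional expectation of $u_t$ given $(A,x,N_t,\sigma_t|_{A^c})$, and these data determine $A_t$ and $W$. Jensen's inequality therefore gives
\begin{equation}\label{eq:remainder}
 \E\frac1{|A|}\sum_{y\in A_t}r(y)^2\le Cn^{-1-1/200}.
\end{equation}

Let $\Psi(z)=(1+z)\log(1+z)-z$. The inequality $\log u\le u-1$ gives
\[
 \Psi(W+r)\le\Psi(W)+r\log(1+W)+\frac{r^2}{1+W}
 \le\frac{W^2}2+C\bigl(n^{-3/2}+n^{-1/2}|r|+r^2\bigr).
\]
The average of the left side over $A_t$ is the relative entropy in~\eqref{eq:chain}. By~\eqref{eq:gram}, the expected average of $W^2$ is $2\norm\zeta^2/n+O(n^{-6/5})$. Together with~\eqref{eq:remainder}, this proves the first claim.

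For the second, take $A=[n]$. The expectation in question is $\E\sum_yW(x,y)(1+W(x,y)+r(y))$ with $x$ uniform. Use $\sum_yW(x,y)=0$, $\sum_yW(x,y)^2=2\norm\zeta^2$ and~\eqref{eq:remainder}.
\end{proof}

\begin{proposition}[Entropy outside a large set]\label{prop:outside}
Uniformly over critical $t$ and sets $B$ with $|B|\ge n/\log^9n$,
\[
 D_t[B]\le\norm{\zeta(t)}^2+o(1).
\]
\end{proposition}
\begin{proof}
Expose the cards in a uniformly random order until $\lceil n^{0.999}\rceil$ remain, and sum Lemma~\ref{lem:term}. This shows that some set $B'$ of that size satisfies $D_t[B']\le\norm\zeta^2+o(1)$. By~\eqref{eq:chain}, the same bound holds for $D_t[B\cup B']$.

Now expose the cards of $B'\setminus B$ one at a time. Every hidden set $A$ along the way contains $B$, so Lemma~\ref{lem:spread} applies to it. Start Proposition~\ref{prop:one}(a) at time $t_1$ from the pair $(A_{t_1},u_{t_1})$. Relative entropy is at most chi-square divergence, so Jensen's inequality gives
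\[
 \iota_t(x,A)\le|A|\,\E\norm{v_t}^2\le C(\log n)^{10}e^{-2\Gamma(t-t_1)}=n^{-1+o(1)}.
\]
There are at most $\lceil n^{0.999}\rceil$ such terms, and their sum is $o(1)$.
\end{proof}

\subsection{The cards inside a compact set}
In this subsection $t$ is any positive integer, and we expose positions instead of cards. Let $D_t^*[A]$ and $\iota_t^*(x,A)$ be defined as above with $\sigma_t^{-1}$ in place of $\sigma_t$. By~\eqref{eq:reverse}, $D_t^*[A]=D_t[JA]$.

The process $X_t=(\sigma_t^{-1},N_t)$ is a random walk on $\mathfrak S_n\times\Z$. Conditioning $X_{t+1}$ on its first or last coin leaves a translate of a copy of $X_t$. Hence
\[
 \Delta_t:=\Hh(X_{t+1})-\Hh(X_t)=I(\epsilon_1;X_{t+1})=I(\epsilon_{t+1};X_{t+1}).
\]
By data processing, $\Delta_t$ is nonincreasing; this observation is classical~\cite{KV}.

For $x\in A$, let $P_x$ be the law of $\sigma_t^{-1}(x)$ given $N_t$ and $\sigma_t^{-1}|_{A^c}$. Put $F_A(x)=\sqrt{P_x}\in\ell^2([n])$. The average of the $P_x$ over $A$ is uniform on the unexposed cards. So~\eqref{eq:KLH} and convexity give
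\begin{equation}\label{eq:iotaF}
 \iota_t^*(x,A)\le\frac{C\log n}{|A|}\sum_{y\in A}\E\norm{F_A(x)-F_A(y)}^2.
\end{equation}

\begin{lemma}[Entropy gained in a sweep]\label{lem:gain}
For every $A$, we have $\E\cD_A(F_A)\le Cn\Delta_t$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:sweep} to $\sigma_{t,t+\tau}$, and fix the value of $\cG$, which is independent of $X_t$. Then $X_{t+\tau}$ is a fixed translate of
$X'=(\sigma_t^{-1}\prod_i\mathsf c_i^{-\omega_i},N_t)$. Since the bits are independent,
\[
 \Hh(X')-\Hh(X_t)=I((\omega_i)_i;X')\ge\sum_iI(\omega_i;X').
\]
The variable $X'$ determines $N_t$ and $\sigma_t^{-1}|_{A^c}$. For $x$ in the support of $\mathsf c_i$, it also determines $\sigma_t^{-1}(\mathsf c_i^{-\omega_i}x)$. Thus~\eqref{eq:JS} gives
\[
 I(\omega_i;X')\ge\tfrac14\E\norm{F_A(x)-F_A(\mathsf c_i^{-1}x)}^2.
\]
Average over the three choices of $x$, and then over $\cG$. By Lemma~\ref{lem:sweep}(c),
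\[
 c\,\E\cD_A(F_A)\le\Hh(X_{t+\tau}\mid\cG)-\Hh(X_t)\le\Hh(X_{t+\tau})-\Hh(X_t)\le\tau\Delta_t.\qedhere
\]
\end{proof}

We expose positions by a greedy rule. Let $A'\subseteq A''$ with $|A'|\ge2$. While the hidden set $A$ strictly contains $A'$, expose an $x\in A\setminus A'$ that minimizes $\iota_t^*(x,A)$. Bounding each minimum by the average and summing the harmonic series gives
\begin{equation}\label{eq:greedy}
 D_t^*[A']-D_t^*[A'']\le(1+\log n)\max_{A'\subseteq A\subseteq A''}\sum_{x\in A\setminus A'}\iota_t^*(x,A).
\end{equation}

\begin{lemma}[One cell]\label{lem:cell}
$D_t-D_t^*[Q_0]\le Cn^{6/5}(\log n)^2\Delta_t$.
\end{lemma}
\begin{proof}
Let $\ell=\lceil n^{2/5}\rceil$ and $A'=\{m+1-\ell,\ldots,m\}\cup\{n\}$. This is a subset of $Q_0$. If $A'\subseteq A\subseteq Q_0$, then $A$ is itself one of the sets $E$ in the definition of $\cD_A$. By~\eqref{eq:iotaF} and Lemma~\ref{lem:gain},
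\[
 \sum_{x\in A}\iota_t^*(x,A)\le C\log n\,\frac n{\ell^2}\,\E\cD_A(F_A)\le Cn^{6/5}\log n\,\Delta_t.
\]
So~\eqref{eq:greedy} gives the required bound for $D_t^*[A']-D_t^*[Q_0]$.

Inside $A'$ we use short words. By the identity in~\eqref{eq:JS}, conditioning on the last coin changes the law of $X_{t+1}$ by at most $\sqrt{2\Delta_t}$ in Hellinger distance. Translation invariance, the triangle inequality and monotonicity of $\Delta_t$ extend this to words. Conditioning on any values of the last $\ell$ coins changes the law of $X_{t+\ell}$ by at most $\ell\sqrt{2\Delta_t}$.

Let $\mathsf w_i$ be the permutation made by $\ell$ steps with a single head, at step $i$. For $i\ne j$, the slot description shows that $\mathsf c=\mathsf w_i^{-1}\mathsf w_j$ is the three-cycle
\[
 m+1-j\ \mapsto\ m+1-i\ \mapsto\ n\ \mapsto\ m+1-j.
\]
The two words have the same number of heads. Hence the laws of $(\sigma_t^{-1},N_t)$ and $(\sigma_t^{-1}\mathsf c,N_t)$ have squared Hellinger distance at most $8\ell^2\Delta_t$.

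Suppose that $n\in A\subseteq A'$ and $|A|\ge3$. For distinct $x,y\in A$, one of these cycles is supported in $A$ and sends $x$ to $y$. Project both laws onto the head count, the restriction to $A^c$, and the value at $x$. This gives $\E\norm{F_A(x)-F_A(y)}^2\le8\ell^2\Delta_t$. By~\eqref{eq:iotaF}, exposing the upper positions of $A'$ until two positions remain costs at most $C\ell^3\log n\,\Delta_t$.
\end{proof}

\begin{proposition}[Entropy inside a rectangle of cells]\label{prop:inside}
There is a set $B$ with $|B|\ge n/\log^9n$ such that, for every $t$,
\[
 D_t-D_t^*[B]\le\frac{\Delta_t}{\Gamma\log^4n}.
\]
\end{proposition}
\begin{proof}
\emph{Choice of the set.} The map $(i,j)\mapsto Q_{i+gj}$ sends neighbors in $\Z^2$ to adjacent cells. Its period lattice has index $L$. Let $z=(z_1,z_2)$ be a shortest nonzero period, and put $\ell_1=|z|$ and $\ell_2=L/\ell_1$. Minkowski's theorem gives $\ell_1\le C\sqrt L\le C'\ell_2$. Applying~\eqref{eq:form} with $b=z_2$ and $a=(z_1+gz_2)/L$ gives $n\Gamma\le C/\ell_2^2$.

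Let $R_i=\lceil\ell_i/\log^4n\rceil$. Take an axis-parallel rectangle with a corner at the origin, made of $R_2$ columns of $R_1$ points. Let the columns point in a coordinate direction in which $z$ has a component of size at least $\ell_1/\sqrt2$.

The rectangle maps injectively to the cells. Indeed, suppose that a difference $z'$ of two of its points is a period. Then $|\det(z,z')|<L$, so the determinant vanishes and $z'$ is an integer multiple of $z$. Since $R_1-1<\ell_1/\sqrt2$, this forces $z'=0$. Let $B$ be the union of these $R_1R_2$ cells. Then $Q_0\subseteq B$ and $|B|\ge cn/\log^8n$.

\emph{Removing a column.} Suppose that $A$ consists of the first $r\ge1$ columns of cells, together with a subset $A^+$ of column $r+1$. We claim that every $F$ satisfies
\begin{equation}\label{eq:column}
 \sum_{x\in A^+}\frac1{|A|}\sum_{y\in A}\norm{F(x)-F(y)}^2\le C\Bigl(r+\frac{R_1^2}r\Bigr)\cD_A(F).
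\end{equation}
For $y\in A\setminus A^+$ let $Q(y)$ be its cell. For $y\in A^+$ let $Q(y)$ be the cell in the same row and in column $r$. Let $\mathcal E$ be the sum of $\norm{\bar F_Q-\bar F_{Q'}}^2$ over the grid edges within the first $r$ columns. Full cells have size $\asymp\sqrt n$, so~\eqref{eq:anova} gives
\[
 \sum_{y\in A}\norm{F(y)-\bar F_{Q(y)}}^2+\sqrt n\,\mathcal E\le C\cD_A(F).
\]
The left side of~\eqref{eq:column} is therefore at most
\[
 C\cD_A(F)+\frac{C\sqrt n}{rR_1}\sum_{Q\text{ in column }r}\ \sum_{Q'\text{ in columns }1,\ldots,r}\norm{\bar F_Q-\bar F_{Q'}}^2.
\]
Join $Q$ to $Q'$ along the row of $Q$ and then along the column of $Q'$. The summand is at most $2r$ times the part of $\mathcal E$ in that row, plus $2R_1$ times the part in that column. Summing proves~\eqref{eq:column}.

\emph{Summation.} Remove the columns from the last to the second. By~\eqref{eq:greedy}, \eqref{eq:iotaF}, \eqref{eq:column} and Lemma~\ref{lem:gain}, removing column $r+1$ raises $D_t^*$ by at most $C(\log n)^2(r+R_1^2/r)n\Delta_t$. Then reduce the first column to $Q_0$, one cell at a time. The same estimate applies, with single cells in the role of columns. Adding Lemma~\ref{lem:cell} and using $R_1\le CR_2$, we get
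\[
 D_t-D_t^*[B]\le C(\log n)^3\bigl(nR_2^2+n^{6/5}\bigr)\Delta_t.
\]
Finally, $nR_2^2\le C/(\Gamma\log^8n)$ and $n^{6/5}\le Cn^{-3/10}/\Gamma$.
\end{proof}

\begin{corollary}[Full-deck entropy budget]\label{cor:budget}
At critical times, $D_t\le\norm{\zeta(t)}^2+o(1)$.
\end{corollary}
\begin{proof}
Conditioning on the last coin shows that $D_t$ is nonincreasing. Bounding relative entropy by chi-square divergence gives
\[
 \Hh(N_{s+1})-\Hh(N_s)=I(\epsilon_1;N_{s+1})\le4\operatorname{Var}\Bigl(\frac{N_{s+1}}{s+1}\Bigr)\le\frac1s.
\]
Put $\lambda=\Gamma\log^4n$, and take $B$ from Proposition~\ref{prop:inside}. Then
\[
 D_{s+2}\le D_{s+1}\le D_s-\Delta_s+\frac1s\le(1-\lambda)D_s+\lambda D_s[JB]+\frac1s.
\]
Iterate over the even $s$ in $[t-1/(\Gamma\log^2n),\,t)$. For these $s$, Proposition~\ref{prop:outside} gives $D_s[JB]\le\norm{\zeta(t)}^2+o(1)$. The starting value is at most $n\log n$ and is multiplied by at most $\exp(-c\log^2n)$. The terms $1/s$ contribute $O(1/(\lambda t))=o(1)$.
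\end{proof}

\section{From the entropy bound to the profile}\label{sec:profile}

For $\sigma\in\mathfrak S_n$ and $\eta,z\in\mathbb C^{\cM}$, define
\[
 Z_\xi(\sigma)=\frac1{\sqrt n}\sum_x\overline{\phi_\xi(x)}\,\phi_\xi(\sigma x),\qquad
 \mathsf L_\eta(z)=\exp\Bigl(2\Re\sum_{\xi\in\cM}\eta_\xi\overline{z_\xi}-\norm\eta^2\Bigr).
\]
Thus $\mathsf L_\eta$ is the density of $G+\eta$ relative to $G$, and
\begin{equation}\label{eq:logL}
 \log\mathsf L_\zeta(Z(\sigma))=\sum_xW(x,\sigma x)-\norm\zeta^2.
\end{equation}
It is enough to argue along subsequences, so we may assume that $|\cM|$ is constant.

\begin{lemma}[The stationary Gaussian limit]\label{lem:clt}
Let $\sigma$ be uniform on $\mathfrak S_n$ or on either sign class. Then $Z(\sigma)$ converges in law to $G$, and $\E e^{\lambda\norm{Z(\sigma)}}$ is bounded for each fixed $\lambda$. In particular, $\E\mathsf L_\eta(Z(\sigma))\to1$ uniformly for bounded $\eta$.
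\end{lemma}
\begin{proof}
We use Hoeffding's combinatorial central limit theorem~\cite{Hoeffding51} in the following form. Suppose that real arrays $a_n(x,y)$ have zero row and column sums, that $\max|a_n|\to0$, and that $n^{-1}\sum_{x,y}a_n(x,y)^2\to v>0$. Then $\sum_xa_n(x,\sigma x)$ converges in law to $N(0,v)$ for $\sigma$ uniform on $\mathfrak S_n$.

By Lemma~\ref{lem:modes}(c), this applies to $2\Re\sum_\xi\eta_\xi\overline{Z_\xi(\sigma)}$ with $v=2\norm\eta^2$, which gives the limit. Exposing $\sigma(1),\sigma(2),\ldots$ in turn produces a martingale for $Z$ with increments $O(n^{-1/2})$. Azuma's inequality then bounds the exponential moments. Finally, a fixed transposition exchanges the sign classes and changes $Z$ by $O(n^{-1/2})$.
\end{proof}

\begin{proposition}[Saturation in relative entropy]\label{prop:saturation}
Let $t$ be critical, and let $U^{N_t}$ be uniform on the sign class prescribed by~\eqref{eq:sign}. Then
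\[
 \E\sum_\sigma\bigl|\Pp(\sigma_t=\sigma\mid N_t)-\mathsf L_\zeta(Z(\sigma))\,U^{N_t}(\sigma)\bigr|\longrightarrow0.
\]
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:clt}, the measure $\mathsf L_\zeta(Z)U^{N_t}$ has mass $1+o(1)$, uniformly in $N_t$. Let $\nu^{N_t}$ be its normalization. By~\eqref{eq:logL}, Lemma~\ref{lem:term} and Corollary~\ref{cor:budget},
\begin{align*}
 \E\,\KL\bigl(\Law(\sigma_t\mid N_t)\,\|\,\nu^{N_t}\bigr)
 &=D_t-\E\sum_xW(x,\sigma_tx)+\norm\zeta^2+o(1)\\
 &\le\norm\zeta^2-2\norm\zeta^2+\norm\zeta^2+o(1)=o(1).
\end{align*}
Pinsker's inequality gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $t$ be critical, and put $\bar{\mathsf L}_n(z)=\E\mathsf L_\zeta(z)$. Average Proposition~\ref{prop:saturation} over $N_t$. If $k$ is even, it shows that $\Law(\sigma_t)$ is within $o(1)$ of $\bar{\mathsf L}_n(Z)U_t$ in $\ell^1$.

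If $k$ is odd, there is an additional term
\[
 \pm\,U_t(\sigma)\,\E\bigl[(-1)^{N_t}\mathsf L_\zeta(Z(\sigma))\bigr].
\]
Replacing $N_t$ by $N_t+1$ reverses the sign in the expectation. It changes the law of $N_t$ by $o(1)$ in total variation, and it changes $\zeta$ by $o(1)$ because of Lemma~\ref{lem:modes}(c). So the expectation is at most $o(1)e^{C\norm{Z(\sigma)}}$ in modulus. By Lemma~\ref{lem:clt}, the additional term is $o(1)$ in $\ell^1$. In both cases,
\[
 d_n(t)=\tfrac12\E_{U_t}\bigl|\bar{\mathsf L}_n(Z)-1\bigr|+o(1).
\]

The vectors $\zeta$ are bounded, so every subsequence has a further subsequence along which their laws converge. Along it, $\bar{\mathsf L}_n$ converges locally uniformly and is bounded by $e^{C\norm z}$. Lemma~\ref{lem:clt} then allows us to replace $Z$ by $G$. This proves~\eqref{eq:main} at critical times.

For odd $t$, the distance $d_n(t)$ lies between $d_n(t+1)$ and $d_n(t-1)$. Since $\zeta(t\pm1)-\zeta(t)=o(1)$ on every trajectory, the same formula follows.
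\end{proof}

\section{Consequences, relation to earlier methods, and scope}

\subsection{What the theorem adds}
Comparing $\Gamma$ with~\eqref{eq:APW} gives $(m/n-o(1))\gamma\le\Gamma\le(1+o(1))\gamma$. The full-deck mixing time therefore has order exactly $\gamma^{-1}\log n$. This removes two logarithms from the upper bounds of~\cite{BMO} and supplies the matching lower bound.

The leading constant is not the one suggested by a single card. For rational $\alpha$, cutoff occurs at $(1-\alpha)^{-1}\log n/(2\gamma)$ to leading order. Proposition~\ref{prop:saturation} also explains how the profile relates to that of the Rudvalis shuffle. Given the number of heads, the deck is asymptotically a Gaussian shift, as in~\cite{Jiang}. The Bessel function appears when the phase of that shift is averaged out.

\subsection{Relation to sweep, collision and exposure methods}
Lemmas~\ref{lem:loss} and~\ref{lem:gain} play the role of the sweep comparison in~\cite{Jiang}, and Proposition~\ref{prop:saturation} is an entropy version of the likelihood-ratio saturation used there. The heat trace over the regular representation in that paper is replaced here by Sections~\ref{sec:one} and~\ref{sec:entropy}.

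Extracting entropy from disjoint collisions is Morris's method~\cite{Morris09}, and Lemma~\ref{lem:gain} is a Dirichlet-form variant of it. Three-card collisions and the reflection symmetry~\eqref{eq:reverse} were used for this shuffle in~\cite{BMO}. Following one particle conditionally on the others goes back to Morris's work on exclusion~\cite{Morris06}. Defant~\cite{Defant} recently combined random exposure with second moments to prove cutoff for adjacent transpositions on a cycle.

\subsection{Scope}
The proof requires $k/n$ to stay away from $0$ and $1$. The regimes $k=o(n)$ and $m=o(n)$ are not treated. We control total variation and relative entropy, and make no claim about the chi-square distance of the full deck.

\end{document}
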